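\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\La}{\mathrm{La}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}

\title{Besov inequalities via heat semigroup on lamplighter graphs:\\ BV functions and embeddings into $L^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

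\begin{abstract}
We prove that the planar lamplighter group $\Z_2\wr\Z^2$ has no bi-Lipschitz embedding into $L^1$, which answers a question of Naor and Peres. The obstruction is an inequality that bounds the heat semigroup oscillations of a function, summed over all scales, by its total variation. It comes from a weak Bakry-\'Emery estimate on the space of lamp configurations. For every $d\ge2$ we deduce that the ball of radius $R$ in $\Z_2\wr\Z^d$ has $L^1$ distortion of order exactly $\log R$, and we determine the compression functions of Lipschitz maps from this group into $L^1$. We also show that, for a finitely generated amenable group $G$, the group $\Z_2\wr G$ embeds bi-Lipschitzly into $L^1$ if and only if $G$ is virtually cyclic.
\end{abstract}

\tableofcontents

\section{Introduction}

A metric induced by a map into $L^1$ is a superposition of cuts. For this reason, the question of whether a space embeds bi-Lipschitzly into $L^1$ is a question about its sets of finite perimeter, or equivalently about its functions of bounded variation (BV). Cheeger and Kleiner \cite{CK} used this point of view to show that the Heisenberg group does not embed into $L^1$. Naor and Young \cite{NY} later found the exact order of the distortion of balls in the discrete Heisenberg groups of dimension at least five, by bounding the oscillations of a set at all scales simultaneously in terms of its perimeter. Related inequalities for nilpotent groups and uniformly convex targets can be found in \cite{Ryoo}.

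The situation for wreath products has been less clear. An element of the lamplighter group $\Z_2\wr G$ consists of a finite set of lit lamps in $G$ and the position of a lamplighter, and distances are given by a traveling salesman problem in $G$. If $G$ is $\Z$ or a free group, then $\Z_2\wr G$ embeds bi-Lipschitzly into $L^1$, see \cite{NP08,CSV,BMSZ21}. Naor and Peres \cite{NP11} proved that $\Z_2\wr\Z^2$ has $L^1$ compression exponent $1$, so that an obstruction, if there is one, must be smaller than every power of the distance. They asked whether this group embeds bi-Lipschitzly into $L^1$. Baudier, Motakis, Schlumprecht and Zs\'ak \cite{BMSZ22} obtained the upper bound $O(\log n)$ for the distortion of the lamplighter space over any $n$-point metric space. We know of no earlier unbounded lower bound for the balls of $\Z_2\wr\Z^d$, in any dimension $d$.

A neighboring problem concerns the transportation cost metric over the planar grid. Naor and Schechtman \cite{NS} proved that it does not embed into $L^1$, and Sobolev inequalities on the base are central to their proof and to its extensions, see \cite{BGS}. Those arguments first replace the embedding by a linear map. No such reduction is used here.

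Our method comes from the work of Alonso-Ruiz, Baudoin, Chen, Rogers, Shanmugalingam and Teplyaev on Dirichlet spaces \cite[Section 4.2]{ABCRST}, which develops a semigroup argument of Ledoux \cite{Ledoux}. They start from the weak Bakry-\'Emery estimate $|\nabla P_tg|\le Ct^{-1/2}\|g\|_\infty$, integrate by parts, and apply the co-area formula to reach the Besov bound
\begin{equation}\label{eq:model}
\sup_{t>0}\ t^{-1/2}\iint p_t(x,y)\,|f(x)-f(y)|\,d\mu(x)\,d\mu(y)\le C\|Df\|.
\end{equation}
We follow the same three steps with the heat semigroup that refreshes all the lamps in a region and leaves the lamplighter in place. The variation $\|Df\|$ is that of the lamplighter graph, where a lamp can be switched only from its own site. Integration by parts connects the two, because the derivative in the lamp at $y$ can be made to fall on the function $f(\cdot,y)$. What remains is an oscillation of $f$ in the position of the lamplighter, and this is controlled by perimeters in the base. Over $\Z^2$ the outcome is an inequality of the form \eqref{eq:model} with a \emph{sum} over dyadic times in place of the supremum. A bi-Lipschitz map would contribute a fixed amount to each term.

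The purpose of this paper is to prove that inequality and to draw sharp conclusions from it. Section~2 fixes notation and recalls the weak Bakry-\'Emery estimate on the discrete cube. Section~3 contains the co-area formula and the integration by parts. The main inequality, Theorem~\ref{thm:plane}, is proved in Section~4, together with a simpler one for bases of isoperimetric dimension larger than two. In Section~5 we answer the question of Naor and Peres in the negative. More precisely, Theorem~\ref{thm:distortion} shows that for $d\ge2$ the least distortion of an embedding into $L^1$ of the ball of radius $R$ in $\Z_2\wr\Z^d$ is comparable to $\log R$. Theorem~\ref{thm:compression} shows that a nondecreasing function $\omega$ bounds from below the compression of some Lipschitz map $\Z_2\wr\Z^d\to L^1$ if and only if
\[
\int_1^\infty\ \sup_{s\ge t}\frac{\omega(s)}{s}\ \frac{dt}{t}<\infty .
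\]
In both theorems the new part is the obstruction. The matching embeddings are variants of those in \cite{NP11,BMSZ22}. Finally, Theorem~\ref{thm:amenable} shows that among finitely generated amenable groups $G$, only the virtually cyclic ones give a lamplighter group $\Z_2\wr G$ that embeds bi-Lipschitzly into $L^1$.

\section{Preliminaries}

\subsection{Lamplighter graphs, distortion, and standing notation}

Let $X$ be a connected graph with degrees at most $\kappa$ and path metric $\dist_X$. We write $\partial E$ for the set of edges with exactly one endpoint in $E$. If $E\subset F\subset X$, then $\partial_FE$ is the set of edges joining $E$ to $F\setminus E$.

\begin{definition}
The lamplighter graph $\La(X)$ has as vertices the pairs $(A,x)$ with $A\subset X$ finite and $x\in X$. The vertex $(A,x)$ is joined to $(A,y)$ for each neighbor $y$ of $x$ (a move), and to $(A\sd\{x\},x)$ (a switch).
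\end{definition}

The path metric of $\La(X)$ is
\begin{equation}\label{eq:tsp}
\dist\big((A,x),(A',x')\big)=|A\sd A'|+\min\sum_{i=1}^n\dist_X(x_{i-1},x_i),
\end{equation}
where the minimum is over all finite sequences $x=x_0,\dots,x_n=x'$ that contain every point of $A\sd A'$. Hence an isometric or bi-Lipschitz embedding of $X$ into $X'$ induces an embedding of the same kind of $\La(X)$ into $\La(X')$. If $X$ is a Cayley graph of $G$, then $\La(X)$ is a Cayley graph of $\Z_2\wr G$, and we identify the two. The group $\Z^d$ carries its standard generators.

We write $L^1$ for an arbitrary real space $L^1(\Omega,\mu)$ and $\|\cdot\|$ for its norm. The $L^1$ distortion $c_1(Z)$ of a metric space $Z$ is the infimum of the numbers $K$ for which some $f:Z\to L^1$ satisfies
\[
K^{-1}\dist(p,p')\le\|f(p)-f(p')\|\le\dist(p,p'),\qquad p,p'\in Z.
\]
Given a nondecreasing $\omega:[1,\infty)\to[0,\infty)$, a map $f$ defined on a set of vertices of a graph \emph{has compression $\omega$} if $\|f(p)-f(p')\|\ge\omega(\dist(p,p'))$ whenever $p\ne p'$.

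The norms $\|\cdot\|_p$ and the pairing $\langle\cdot,\cdot\rangle$ on finite sets refer to counting measure. The letters $c,C$ denote positive constants, which are absolute unless a dependence is indicated.

\subsection{The heat semigroup on lamp configurations}

Fix finite non-empty sets $Y\subset F\subset X$. For a real function $g$ on the subsets of $F$ and for $y\in F$, set
\[
D_yg(A)=\tfrac12\big(g(A)-g(A\sd\{y\})\big).
\]
With respect to the uniform probability on subsets of $F$, the Walsh functions $\chi_U(A)=(-1)^{|U\cap A|}$, $U\subset F$, form an orthonormal basis. We write $g=\sum_U\hat g(U)\chi_U$. The operator $D_y$ is the orthogonal projection onto the span of the $\chi_U$ with $y\in U$. The heat semigroup of the lamps in $Y$ is
\[
P_t=\exp\Big(-t\sum_{y\in Y}D_y\Big),\qquad P_t\chi_U=e^{-t|U\cap Y|}\chi_U .
\]
Let $N=N_t^Y$ be the random set that contains each point of $Y$ independently with probability $q=(1-e^{-t})/2$. Then $P_tg(A)$ is the mean of $g(A\sd N)$ over $N$.

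The next lemma is the usual nearest neighbor bound for a tour through random points. It says that this noise is expensive for the lamplighter to produce.

\begin{lemma}\label{lem:tour}
Let $0<t\le1$ and $r>0$. Suppose that $t|Y|\ge32$ and that every open ball of radius $r$ in $X$ has at most $1/t$ points. Then, with probability at least $1/32$, we have for all $(A,x)\in\La(X)$
\[
\dist\big((A,x),(A\sd N_t^Y,x)\big)\ge rt|Y|/32 .
\]
\end{lemma}

\begin{proof}
We have $t/4\le q\le t/2$, so $a=q|Y|\ge8$. Let $I$ be the number of points of $N$ that have no other point of $N$ at distance less than $r$. A given point of $Y$ is counted with probability at least $q(1-q/t)\ge q/2$. Thus $\E I\ge a/2$, while $\E I^2\le\E|N|^2\le a^2+a\le2a^2$. By the Paley--Zygmund inequality, $I\ge a/4\ge2$ with probability at least $1/32$. On that event any path through all points of $N$ has length at least $r(I-1)\ge ra/8\ge rt|Y|/32$.
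\end{proof}

\subsection{The weak Bakry-\'Emery estimate}

The following estimate is well known. What matters is that its constant does not depend on $|Y|$. The proof uses the formula for $D_yP_t$ from \cite{IVV}.

\begin{lemma}\label{lem:wBE}
For every $g$, every $t>0$ and every $A\subset F$,
\begin{equation}\label{eq:wBE}
\sum_{y\in Y}|D_yP_tg(A)|^2\le\frac{1}{2t}\,\|g\|_\infty^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\pi$ be the law of $N$ and put $\xi_y=\frac12\big(1-\pi(N\sd\{y\})/\pi(N)\big)$. For fixed $A$, the substitution $N\mapsto N\sd\{y\}$ gives $D_yP_tg(A)=\E_N[g(A\sd N)\,\xi_y]$. The variable $\xi_y$ depends only on whether $y\in N$. So the $\xi_y$ are independent, with mean zero and variance
\[
\frac14\Big(\frac{q^2}{1-q}+\frac{(1-q)^2}{q}-1\Big)=\frac{(1-2q)^2}{4q(1-q)}=\frac1{e^{2t}-1}\le\frac1{2t}.
\]
Bessel's inequality now gives \eqref{eq:wBE}.
\end{proof}

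\section{Variation, co-area formula and duality}

For a finite set $F\subset X$, let $\La(F)$ be the set of pairs $(A,x)$ with $A\subset F$ and $x\in F$. Distances are always measured in $\La(X)$. From now on, $\E$ denotes the mean over a uniformly distributed $A\subset F$ and an independent noise $N$.

\subsection{Variation and co-area formula}

\begin{definition}
For $f:\La(F)\to L^1$ and $Y\subset F$, set
\[
\cM(f)=\E\sum_{\{x,y\}}\|f(A,x)-f(A,y)\|,\qquad
\cS_Y(f)=\E\sum_{y\in Y}\|f(A\sd\{y\},y)-f(A,y)\|,
\]
where the first sum is over the edges with both endpoints in $F$. The variation of $f$ is $\|Df\|=\cM(f)+\cS_F(f)$. The heat semigroup oscillation of $f$ in $Y$ at time $t$ is
\[
\cB_t(f;Y)=\frac1{|Y|}\sum_{x\in Y}\E\,\|f(A\sd N_t^Y,x)-f(A,x)\| .
\]
\end{definition}

The quantity $\cB_t$ plays the part of the double integral in \eqref{eq:model}. If $f$ is $1$-Lipschitz and has compression $\omega$, and if $r,t,Y$ are as in Lemma~\ref{lem:tour}, then
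\begin{equation}\label{eq:test}
\|Df\|\le(\kappa+1)|F|,\qquad \cB_t(f;Y)\ge\frac1{32}\,\omega\Big(\frac{rt|Y|}{32}\Big).
\end{equation}

\begin{lemma}\label{lem:coarea}
If an inequality $\sum_{i=1}^na_i\cB_{t_i}(f;Y_i)\le K\|Df\|$, with $a_i\ge0$, holds for all $f:\La(F)\to\{0,1\}$, then it holds for all $f:\La(F)\to L^1$.
\end{lemma}

\begin{proof}
For $z\in\Omega$ and $s\in\R$, let $f_{z,s}(p)$ equal $1$ if $f(p)(z)>s$ and $0$ otherwise. We have the co-area formula
\[
\|f(p)-f(p')\|=\int_\Omega\int_\R|f_{z,s}(p)-f_{z,s}(p')|\,ds\,d\mu(z).
\]
Each side of the inequality is a finite sum of such distances with non-negative coefficients. It remains to apply the hypothesis to $f_{z,s}$ and integrate.
\end{proof}

\subsection{Integration by parts}

Let $f:\La(F)\to\{0,1\}$, let $Y\subset F$ and let $t>0$. We split $f$ into its mean over the positions in $Y$ and a remainder:
\[
g(A)=\frac1{|Y|}\sum_{y\in Y}f(A,y),\qquad h_A(y)=f(A,y)-g(A),\quad y\in Y.
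\]
We also set
\[
\sigma=\E\big[g\,(g-P_tg)\big]=\sum_U\big(1-e^{-t|U\cap Y|}\big)\hat g(U)^2,
\qquad
\Psi_A(y)=\int_0^tD_yP_sg(A)\,ds,\quad y\in Y.
\]

\begin{proposition}\label{prop:duality}
With this notation the following hold.
\begin{enumerate}
\item[(i)] $\cB_t(f;Y)\le2\sigma+4|Y|^{-1}\,\E\|h_A\|_2^2$.
\item[(ii)] $\sigma\le\E|\langle\Psi_A,h_A\rangle|+t\,\cS_Y(f)$.
\item[(iii)] For every $A$ we have $\|\Psi_A\|_\infty\le t$ and $\|\Psi_A\|_2\le\sqrt t$.
\item[(iv)] For every partition $\mathcal Q$ of $Y$ we have $\E\sum_{Q\in\mathcal Q}\big(\sum_{y\in Q}\Psi_A(y)\big)^2\le\sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $A'=A\sd N$, which is again uniformly distributed. Since $f$ takes the values $0$ and $1$, and $h_A,h_{A'}$ have mean zero on $Y$,
\[
\frac1{|Y|}\sum_{x\in Y}|f(A',x)-f(A,x)|=\frac1{|Y|}\sum_{x\in Y}|f(A',x)-f(A,x)|^2
=|g(A')-g(A)|^2+\frac{\|h_{A'}-h_A\|_2^2}{|Y|}.
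\]
As $\E|g(A')-g(A)|^2=2\sigma$, this gives (i).

By the heat equation, $\sum_{y\in Y}\Psi_A(y)=g(A)-P_tg(A)$. In the term of index $y$ we write $g(A)=f(A,y)-h_A(y)$, and obtain
\[
\sigma=\sum_{y\in Y}\E\big[\Psi_A(y)g(A)\big]=\sum_{y\in Y}\E\big[\Psi_A(y)f(A,y)\big]-\E\langle\Psi_A,h_A\rangle .
\]
The function $A\mapsto\Psi_A(y)$ lies in the range of the orthogonal projection $D_y$. We may therefore replace $f(\cdot,y)$ by $D_yf(\cdot,y)$ in the last sum. Since $0\le P_sg\le1$, we have $|\Psi_A(y)|\le t$. This proves (ii) and the first bound in (iii). The second bound follows from \eqref{eq:wBE}, applied to $g-\frac12$:
\[
\|\Psi_A\|_2\le\int_0^t\frac{ds}{2\sqrt{2s}}\le\sqrt t .
\]

Finally, for $Q\subset Y$,
\[
\sum_{y\in Q}\Psi_A(y)=\sum_{U:\,U\cap Y\ne\emptyset}\frac{|U\cap Q|}{|U\cap Y|}\big(1-e^{-t|U\cap Y|}\big)\hat g(U)\chi_U(A).
\]
Parseval's identity and the inequality $\sum_{Q\in\mathcal Q}|U\cap Q|^2\le|U\cap Y|^2$ give (iv).
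\end{proof}

\section{BV functions and heat semigroup-based Besov inequalities}

\subsection{Over the planar grid, the variation controls the sum over all scales}

In this subsection $X=\Z^2$ and $F=\{0,\dots,2^M-1\}^2$. For $0\le k\le M$, let $\cD_k$ be the partition of $F$ into dyadic squares of side $2^k$. The principal inequality of the paper is the following. Observe that the weight $2^j$ is $t^{-1/2}$ at the time $t=4^{-j}$, as in \eqref{eq:model}.

\begin{theorem}\label{thm:plane}
Let $J$ be a finite set of positive integers, and for $j\in J$ let $m_j$ be an integer with $2j\le m_j\le M$. Then for every $f:\La(F)\to L^1$,
\begin{equation}\label{eq:plane}
\sum_{j\in J}2^j\sum_{Y\in\cD_{m_j}}\cB_{4^{-j}}(f;Y)\le C\,\|Df\|,
\end{equation}
where $C$ is an absolute constant.
\end{theorem}

The proof has two parts, which are linked by a Besov seminorm on the base. For $u:F\to\R$, let $u_k$ be the function obtained by averaging $u$ over each square of $\cD_k$, and let $\delta_ku=u_k-u_{k+1}$. For $Y\in\cD_m$ and $0\le k<m$, put
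\[
b_k(u;Y)=2^{-k/3}\,\|\one_Y\,\delta_ku\|_{3/2}.
\]
The function $\delta_ku$ takes a constant value $a_Q$ on each square $Q\in\cD_k$. In terms of the vector $a=(a_Q)_{Q\subset Y}$,
\begin{equation}\label{eq:coeff}
b_k(u;Y)=2^k\|a\|_{3/2}.
\end{equation}
Proposition~\ref{prop:onescale} bounds each term of \eqref{eq:plane} by the $b_k$, with weights that decay away from $k=j$. Proposition~\ref{prop:BV} bounds the resulting sum by a perimeter.

\subsubsection{From the heat semigroup to the Besov seminorm of the base}

\begin{proposition}\label{prop:onescale}
Let $f:\La(F)\to\{0,1\}$, let $Y\in\cD_m$ and let $1\le j\le m$. Then
\[
2^j\,\cB_{4^{-j}}(f;Y)\le C\sum_{k=0}^{m-1}2^{-|k-j|/4}\,\E\,b_k(f(A,\cdot);Y)+C\,2^{-j}\cS_Y(f).
\]
\end{proposition}

\begin{proof}
We use Proposition~\ref{prop:duality} with $t=4^{-j}$. Write $u=f(A,\cdot)$ and $b_k=b_k(u;Y)$, and set
\[
T=2^j\sigma,\qquad W=\sum_{k=0}^{m-1}2^{-|k-j|/4}\,\E b_k .
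\]
On $Y$ we have $h_A=\sum_{k<m}\delta_ku$. We estimate the pairing of $\Psi_A$ with each term of this sum.

Suppose first that $k\le j$. Part (iii) of Proposition~\ref{prop:duality} gives
$\|\Psi_A\|_3\le\|\Psi_A\|_2^{2/3}\|\Psi_A\|_\infty^{1/3}\le2^{-4j/3}$. By H\"older's inequality,
\begin{equation}\label{eq:fine}
2^j\,\E|\langle\Psi_A,\delta_ku\rangle|\le2^{-(j-k)/3}\,\E b_k .
\end{equation}

Suppose next that $k>j$. For the squares $Q\in\cD_k$ contained in $Y$, let $a_Q$ be the value of $\delta_ku$ on $Q$ and let $\lambda_Q=\sum_{y\in Q}\Psi_A(y)$. Then $|\langle\Psi_A,\delta_ku\rangle|\le\|a\|_2\|\lambda\|_2$. Since $u$ takes values in $[0,1]$, we have $|a_Q|\le1$, and \eqref{eq:coeff} yields
\[
\|a\|_2\le\|a\|_{3/2}^{3/4}=(2^{-k}b_k)^{3/4}.
\]
We have two bounds for $\lambda$. By (iii) and the Cauchy--Schwarz inequality, $\|\lambda\|_2^2\le4^k\|\Psi_A\|_2^2\le4^{k-j}$ for every $A$. By (iv), $\E\|\lambda\|_2^2\le\sigma$. Together they give $\E\|\lambda\|_2^4\le4^{k-j}\sigma$. H\"older's inequality in the variable $A$ then shows that
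\begin{equation}\label{eq:coarse}
2^j\,\E|\langle\Psi_A,\delta_ku\rangle|\le2^j\big(2^{-k}\E b_k\big)^{3/4}\big(4^{k-j}\sigma\big)^{1/4}
=2^{-(k-j)/4}(\E b_k)^{3/4}\,T^{1/4}.
\end{equation}

The weights $2^{-(k-j)/4}$ are summable over $k>j$, so $\sum_{j<k<m}2^{-(k-j)/4}(\E b_k)^{3/4}\le CW^{3/4}$. Inserting \eqref{eq:fine} and \eqref{eq:coarse} in (ii), we get
\[
T\le W+CW^{3/4}T^{1/4}+2^{-j}\cS_Y(f).
\]
By Young's inequality the middle term is at most $T/2+CW$. Hence
\begin{equation}\label{eq:T}
T\le CW+2^{1-j}\cS_Y(f).
\end{equation}

It remains to treat the second term in (i). For any $k<m$, the vector $a$ has $4^{m-k}$ entries, each of modulus at most $1$. Therefore
\[
\|\one_Y\delta_ku\|_2^2=4^k\|a\|_2^2\le4^k\|a\|_1\le4^k\,4^{(m-k)/3}\|a\|_{3/2}=2^k\,4^{(m-k)/3}\,b_k .
\]
The functions $\delta_ku$ are orthogonal on $Y$, and $|k-j|\le(m-j)+(m-k)$. It follows that
\[
\frac{2^j}{|Y|}\,\E\|h_A\|_2^2\le\sum_{k<m}2^{-(m-j)-(m-k)/3}\,\E b_k\le W .
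\]
This bound, \eqref{eq:T} and (i) prove the proposition.
\end{proof}

\subsubsection{From the Besov seminorm of the base to the perimeter}

The next statement is a discrete and localized form of the embedding of $BV(\R^2)$ into the homogeneous Besov space $\dot B^{1/3}_{3/2,1}(\R^2)$, which goes back to Kolyada \cite{Kolyada}. The localization is what allows the size of the squares $Y$ to depend on $j$.

\begin{proposition}\label{prop:BV}
Let $J$ and $(m_j)$ be as in Theorem~\ref{thm:plane}. For every $E\subset F$,
\begin{equation}\label{eq:BV}
\sum_{j\in J}\ \sum_{k=0}^{m_j-1}2^{-|k-j|/4}\sum_{Y\in\cD_{m_j}}b_k(\one_E;Y)\le C\,|\partial_FE| .
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1:} We reduce to the case where $E$ and $F\setminus E$ are non-empty and connected. The left side of \eqref{eq:BV} is a seminorm of $\one_E$ that vanishes on constants. The boundaries of the components of $E$ partition $\partial_FE$, so we may assume that $E$ is non-empty and connected. Then $\one_E=1-\sum_i\one_{H_i}$, where the $H_i$ are the components of $F\setminus E$, and $\sum_i|\partial_FH_i|=|\partial_FE|$. Every $H_i$ is adjacent to $E$, so each set $F\setminus H_i$ is connected. This gives the reduction.

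For such a set $E$, let $\ell=|\partial_FE|\ge1$ and let $Z$ be the set of endpoints of the edges of $\partial_FE$. These edges form a minimal cut of the plane graph $F$, so their dual edges form a cycle of the dual graph \cite[Section 4.6]{Diestel}. The cycle passes through the outer face at most once. We can therefore list the edges of $\partial_FE$ so that consecutive ones are sides of a common unit square. Any $2^i$ consecutive edges in the list meet a bounded number of squares of $\cD_i$. Thus
\begin{equation}\label{eq:cover}
Z\text{ meets at most }C(1+2^{-i}\ell)\text{ squares of }\cD_i,\qquad 0\le i\le M.
\end{equation}

\textbf{Step 2:} We show that for $0\le k<m\le M$,
\begin{equation}\label{eq:bond}
\sum_{Y\in\cD_m}b_k(\one_E;Y)\le C\ell\,\Big(\min\big\{2^k/\ell,\ \ell/2^k\big\}^{1/3}+2^{-(m-k)/3}\Big).
\end{equation}
The function $\delta_k\one_E$ vanishes on each square of $\cD_{k+1}$ that misses $Z$, because $\one_E$ is constant there.

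Suppose that $2^k\le\ell$. By \eqref{eq:cover}, at most $C2^{-k}\ell$ of the values $a_Q$ are non-zero, and the corresponding squares lie in at most $C(1+2^{-m}\ell)$ squares $Y$. Since $|a_Q|\le1$, H\"older's inequality and \eqref{eq:coeff} give
\[
\sum_{Y\in\cD_m}b_k(\one_E;Y)\le C\,2^k(1+2^{-m}\ell)^{1/3}(2^{-k}\ell)^{2/3}=C\ell\,\big(2^k/\ell+2^{k-m}\big)^{1/3}.
\]

Suppose now that $2^k>\ell$. Then $\ell<2^M$, so $\one_E$ is constant on some row and on some column of $F$. Every row meets every column, so $\one_E$ has one and the same value on all rows and columns where it is constant. A point where it has the other value lies in one of at most $\ell$ rows and in one of at most $\ell$ columns. Hence $\min\{|E|,|F\setminus E|\}\le\ell^2$. Averaging is a contraction for $\|\cdot\|_{3/2}$, and so $\|\delta_k\one_E\|_{3/2}\le2\ell^{4/3}$. By \eqref{eq:cover}, at most $C$ squares $Y$ contribute. Their total is at most $C2^{-k/3}\ell^{4/3}$, and \eqref{eq:bond} is proved.

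\textbf{Step 3:} We insert \eqref{eq:bond} in \eqref{eq:BV}. For the first term, summing in $j$ and then in $k$,
\[
\sum_{k\ge0}\sum_{j\in J}2^{-|k-j|/4}\min\big\{2^k/\ell,\ \ell/2^k\big\}^{1/3}\le C .
\]
For the second term we use $|k-j|+(m_j-k)\ge m_j-j\ge j$, which gives
\[
\sum_{j\in J}\sum_{k<m_j}2^{-|k-j|/4}\,2^{-(m_j-k)/3}\le\sum_{j\in J}2^{-j/4}\sum_{k<m_j}2^{-(m_j-k)/12}\le C.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
By Lemma~\ref{lem:coarea} we may assume that $f$ takes values in $\{0,1\}$. Let $E_A=\{x\in F: f(A,x)=1\}$, so that $\cM(f)=\E|\partial_FE_A|$. We sum the estimate of Proposition~\ref{prop:onescale} over $Y\in\cD_{m_j}$ and $j\in J$, and apply Proposition~\ref{prop:BV} to each $E_A$. Since $\sum_{Y\in\cD_{m_j}}\cS_Y(f)=\cS_F(f)$, the left side of \eqref{eq:plane} is at most
\[
C\,\E|\partial_FE_A|+C\sum_{j\in J}2^{-j}\cS_F(f)\le C\,\|Df\|.\qedhere
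\]
\end{proof}

\subsection{Above dimension two, an isoperimetric inequality suffices}

We return to a general graph $X$. For $v\ge1$ and $s\ge0$ put $\phi_v(s)=\min\{s,\sqrt{vs}\}$.

\begin{proposition}\label{prop:high}
Let $F\subset X$ be finite. Let $v_1,\dots,v_n\in[1,|F|]$, and let $r_1,\dots,r_n>0$ satisfy $\sum_j1/r_j\le2$. Suppose that
\begin{equation}\label{eq:iso}
\sum_{j=1}^n\frac{\phi_{v_j}(|E|)}{r_j}\le K\,|\partial_FE|\qquad\text{for all }E\subset F\text{ with }|E|\le|F|/2 .
\end{equation}
Then for every $f:\La(F)\to L^1$,
\[
\sum_{j=1}^n\frac{v_j}{r_j}\,\cB_{1/v_j}(f;F)\le(8K+4)\,\|Df\| .
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:coarea} we may assume that $f$ takes values in $\{0,1\}$. Let $E_A$ be the smaller of the sets $\{f(A,\cdot)=0\}$ and $\{f(A,\cdot)=1\}$. We apply Proposition~\ref{prop:duality} with $Y=F$ and $t=1/v$, where $1\le v\le|F|$. Then $\|h_A\|_1\le2|E_A|$ and $\|h_A\|_2^2\le|E_A|$. By (iii),
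\[
|\langle\Psi_A,h_A\rangle|\le\min\big\{2t|E_A|,\ \sqrt{t|E_A|}\big\}\le2t\,\phi_v(|E_A|).
\]
Moreover $|E_A|/|F|\le\min\{1,t|E_A|\}\le t\,\phi_v(|E_A|)$. Parts (i) and (ii) now give
\[
v\,\cB_{1/v}(f;F)\le8\,\E\,\phi_v(|E_A|)+2\,\cS_F(f).
\]
We take $v=v_j$, divide by $r_j$ and sum. The claim follows from \eqref{eq:iso} and $\E|\partial_FE_A|=\cM(f)$.
\end{proof}

\begin{remark}
In $\Z^d$ the natural choice is $r_j=2^j$ and $v_j\simeq r_j^d$. For $d\ge3$ the left side of \eqref{eq:iso} is then at most a constant times $|E|^{1-1/d}$. For $d=2$ it can be as large as $|E|^{1/2}\log|E|$, and the extra logarithm cancels the whole gain from summing over scales. This is why the planar case needs the cancellation recorded in Proposition~\ref{prop:duality}(iv).
\end{remark}

\section{Embeddings of lamplighter groups into $L^1$}

\subsection{Distortion and compression of $\Z_2\wr\Z^d$}

We begin with the embeddings that show our obstructions to be sharp. As in \cite{NP11}, they record the lamp configuration in cubes away from the lamplighter, and as in \cite{BMSZ22} the lower bound comes from a comparison with a random tree. An $L^1$ pseudometric is one of the form $\|f(p)-f(p')\|$. A pointwise convergent sum of such pseudometrics, with non-negative weights, is again one.

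\begin{lemma}\label{lem:upper}
There are $L^1$ pseudometrics $\rho_k$, $k\ge-1$, on $\La(\Z^d)$ such that, whenever $s=\dist(p,p')\ge1$,
\[
\rho_k(p,p')\le2s\quad\text{for all }k,\qquad\text{and}\qquad s\le8d\sum_{k:\ 2^k<2ds}\rho_k(p,p').
\]
\end{lemma}

\begin{proof}
Write $p=(A,x)$ and $p'=(A',x')$, and set $\rho_{-1}(p,p')=|A\sd A'|$. For $k\ge0$, let $\mathcal C_k$ be the family of all translates of $\{0,\dots,2^k-1\}^d$ in $\Z^d$. The label of $Q\in\mathcal C_k$ at $(A,x)$ is a special symbol $*$ if $x\in Q$, and is the set $A\cap Q$ otherwise. Define
\[
\rho_k(p,p')=2^{k(1-d)}\,\#\{Q\in\mathcal C_k:\ Q\text{ has different labels at }p\text{ and }p'\}.
\]
Sending the labels to distinct basis vectors of $\ell^1$ shows that this is an $L^1$ pseudometric. A switch changes no label. A move changes only the labels of the $2\cdot2^{k(d-1)}$ cubes that contain exactly one of its endpoints. This proves the first inequality.

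Let $Z=(A\sd A')\cup\{x,x'\}$, a set of diameter at most $s$, and let $n$ be the least integer with $2^n\ge2ds$. Translate the dyadic partitions of $\Z^d$ by a uniformly random vector of $\{0,\dots,2^n-1\}^d$. For $0\le k\le n$, let $\nu_k$ be the number of resulting cubes of side $2^k$ that meet $Z$. A cube that meets $Z$ and does not contain $x$ has different labels at $p$ and $p'$. Each member of $\mathcal C_k$ belongs to the random partition with probability $2^{-kd}$. So the mean of $2^k(\nu_k-1)$ is at most $\rho_k(p,p')$.

With probability at least $1-ds2^{-n}\ge1/2$ we have $\nu_n=1$. In that case we build a spanning tree of $Z$ scale by scale. To pass from side $2^k$ to side $2^{k+1}$, we join the pieces that lie in a common cube, using $\nu_k-\nu_{k+1}\le\nu_k-1$ edges of length at most $d\,2^{k+1}$. There is a walk from $x$ to $x'$ through all of $Z$ that uses each edge of the tree at most twice. By \eqref{eq:tsp},
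\[
s-\rho_{-1}(p,p')\le4d\sum_{k=0}^{n-1}2^k(\nu_k-1)\qquad\text{when }\nu_n=1.
\]
The right side is always non-negative, and taking its mean gives the second inequality.
\end{proof}

\begin{theorem}\label{thm:distortion}
Let $d\ge2$ and $R\ge2$, and let $B_R$ be a ball of radius $R$ in $\Z_2\wr\Z^d$. Then
\[
c\log R\le c_1(B_R)\le C\,d\log(dR).
\]
In particular, $\Z_2\wr\Z^2$ has no bi-Lipschitz embedding into $L^1$.
\end{theorem}

\begin{proof}
For the upper bound, use the sum of the $\rho_k$ over all $k$ with $2^k<4dR$.

For the lower bound we may take $d=2$, because $\La(\Z^2)$ embeds isometrically into $\La(\Z^d)$. Let $F$, $J$ and $(m_j)$ be as in Theorem~\ref{thm:plane}, with $j\ge3$ for all $j\in J$. Let $f:\La(F)\to L^1$ be $1$-Lipschitz with compression $\omega$. An open ball of radius $2^{j-1}$ in $\Z^2$ has at most $4^j$ points, and $4^{-j}|Y|\ge4^j\ge32$ for $Y\in\cD_{m_j}$. Thus \eqref{eq:test} applies with $t=4^{-j}$ and $r=2^{j-1}$, and gives
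\[
\|Df\|\le5|F|,\qquad\cB_{4^{-j}}(f;Y)\ge\frac{\omega(s_j)}{32},\qquad\text{where }s_j=2^{2m_j-j-6}.
\]
There are $4^{-m_j}|F|$ squares in $\cD_{m_j}$, and $2^j4^{-m_j}=1/(64s_j)$. Theorem~\ref{thm:plane} therefore yields
\begin{equation}\label{eq:sum}
\sum_{j\in J}\frac{\omega(s_j)}{s_j}\le C .
\end{equation}

We may assume that $R$ is large and that $B_R$ is centered at $(\emptyset,0)$. Let $M$ be the largest integer with $4^{M+1}\le R$. Any point of $\La(F)$ is reached from $(\emptyset,0)$ by sweeping $F$ row by row, switching lamps on the way, and then walking to the final position. This takes fewer than $4|F|$ steps, so $\La(F)\subset B_R$. For an embedding of $B_R$ with distortion $K$, apply \eqref{eq:sum} with $\omega(s)=s/K$, $J=\{3,\dots,\lfloor M/2\rfloor\}$ and $m_j=2j$. We get $K\ge|J|/C\ge c\log R$.
\end{proof}

The freedom in the choice of the $m_j$ gives a complete description of the possible compression functions.

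\begin{theorem}\label{thm:compression}
Let $d\ge2$, let $\omega:[1,\infty)\to[0,\infty)$ be nondecreasing, and put $\omega^*(t)=\sup_{s\ge t}\omega(s)/s$. There is a Lipschitz map $\Z_2\wr\Z^d\to L^1$ with compression $\omega$ if and only if
\begin{equation}\label{eq:integral}
\int_1^\infty\omega^*(t)\,\frac{dt}{t}<\infty .
\end{equation}
\end{theorem}

\begin{proof}
The function $\omega^*$ is nonincreasing. If it is finite at some $t$ then it is finite everywhere, because $\omega^*(1)\le\max\{\omega(t),\omega^*(t)\}$.

Suppose that such a map exists. After scaling the map and $\omega$, we may assume that it is $1$-Lipschitz. Then \eqref{eq:sum} holds for every finite $J\subset\{3,4,\dots\}$ and all integers $m_j\ge2j$, since $M$ can be taken as large as needed. Given $j$ and $s\ge2^{3j-6}$, we can choose $m_j\ge2j$ so that $s\le s_j\le4s$, and then $\omega(s_j)/s_j\ge\omega(s)/(4s)$. These choices are independent for different $j$. Taking suprema, we obtain $\sum_{j\ge3}\omega^*(2^{3j-6})\le4C$, which implies \eqref{eq:integral}.

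Conversely, assume \eqref{eq:integral}. The numbers $w_k=\omega^*(\max\{1,2^k/(2d)\})$, $k\ge-1$, are summable, and $w_k\ge\omega(s)/s$ whenever $s\ge1$ and $2^k<2ds$. By Lemma~\ref{lem:upper}, the $L^1$ pseudometric $8d\sum_kw_k\rho_k$ is induced by a Lipschitz map with compression $\omega$.
\end{proof}

\begin{remark}
If $\omega(t)/t$ is nonincreasing, then \eqref{eq:integral} reads $\int_1^\infty\omega(t)\,t^{-2}\,dt<\infty$. For instance, a compression of order $t/(\log t)^\alpha$ at infinity is possible exactly when $\alpha>1$.
\end{remark}

\subsection{For amenable $G$, $\Z_2\wr G$ embeds only when $G$ is virtually cyclic}

In this subsection $X$ is the Cayley graph, of degree $\kappa$, of a finitely generated group $G$, and $V(r)$ is the number of points in a closed ball of radius $r$. We use amenability in the form $\inf|\partial F|/|F|=0$, the infimum being over finite non-empty sets.

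\begin{theorem}\label{thm:amenable}
Let $G$ be a finitely generated amenable group. Then $\Z_2\wr G$ embeds bi-Lipschitzly into $L^1$ if and only if $G$ has a cyclic subgroup of finite index.
\end{theorem}

To apply Proposition~\ref{prop:high}, we need finite sets that inherit the isoperimetric inequality of $G$. We find them by minimizing a modified F\o lner ratio. Optimal sets are used for a similar purpose in the study of separation profiles \cite{GLC}.

\begin{lemma}\label{lem:folner}
Suppose that $G$ is amenable and that $V(r)/r^2\to\infty$. There are a constant $K$ and integers $r_j\ge1$ with $\sum_{j\ge1}1/r_j\le2$ that have the following property. For every $n$ there is a finite set $F$ that satisfies \eqref{eq:iso} with $v_j=V(r_j)$, and such that $|F|\ge32\,v_j$ for all $j\le n$.
\end{lemma}

\begin{proof}
\textbf{Step 1:} We prove the corresponding inequality in $X$. The function $V(r)/r^2$ attains a minimum on every half-line of positive integers, and these minima tend to infinity. So we can choose the $r_j$ inductively with
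\[
r_{j+1}\ge2r_j,\qquad\frac{\sqrt{v_{j+1}}}{r_{j+1}}\ge2\,\frac{\sqrt{v_j}}{r_j},\qquad\frac{\sqrt{V(r)}}{r}\ge\frac{\sqrt{v_j}}{r_j}\ \text{ for all integers }r\ge r_j .
\]
Let $E$ be finite and non-empty, and let $r\ge1$ be the least integer with $V(r)\ge2|E|$. Then $V(r)\le2(\kappa+1)|E|$. We recall the argument of Coulhon and Saloff-Coste \cite{CSC}. If $\gamma\in G$ has length at most $r$, then $|E\gamma\setminus E|\le r|\partial E|$, while the mean of $|E\gamma\setminus E|$ over all such $\gamma$ is at least $|E|/2$. Hence $|E|/r\le2|\partial E|$. Separating the indices with $r_j>r$ from those with $r_j\le r$, we obtain
\begin{equation}\label{eq:global}
\sum_{j\ge1}\frac{\phi_{v_j}(|E|)}{r_j}\le\frac{2|E|}{r}+\frac{2\sqrt{|E|\,V(r)}}{r}\le K_0\,|\partial E|,
\end{equation}
where $K_0$ depends only on $\kappa$.

\textbf{Step 2:} We choose $F$. Fix $n$, let $\Phi=\sum_{j\le n}\phi_{v_j}/r_j$, and set
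\[
\Lambda(E)=\frac{2K_0|\partial E|-\Phi(|E|)}{|E|}.
\]
By \eqref{eq:global}, $\Lambda(E)$ lies between $K_0|\partial E|/|E|$ and $2K_0|\partial E|/|E|$. Take a finite non-empty set $F_0$ with $|\partial F_0|\le|F_0|/(64v_n)$, and let $F$ minimize $\Lambda$ among the non-empty subsets of $F_0$. Since $G$ is infinite, $1\le|\partial F|\le|F|/(32v_n)$. This is the required lower bound on $|F|$.

Let $E\subset F$ with $0<|E|\le|F|/2$, and let $E'=F\setminus E$. By minimality,
\[
|E|\Lambda(E)+|E'|\Lambda(E')\ge|F|\Lambda(F).
\]
Since $|\partial E|+|\partial E'|-|\partial F|=2|\partial_FE|$, this means that
\begin{equation}\label{eq:split}
4K_0\,|\partial_FE|\ge\Phi(|E|)-\big(\Phi(|F|)-\Phi(|E'|)\big).
\end{equation}
For $j\le n$ we have $|F|\ge|E'|\ge\max\{|E|,v_j\}$, and therefore
\[
\phi_{v_j}(|F|)-\phi_{v_j}(|E'|)=\frac{\sqrt{v_j}\,|E|}{\sqrt{|F|}+\sqrt{|E'|}}\le\frac{\sqrt{v_j}\,|E|}{2\max\{\sqrt{|E|},\sqrt{v_j}\}}=\frac12\,\phi_{v_j}(|E|).
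\]
So the right side of \eqref{eq:split} is at least $\Phi(|E|)/2$, and \eqref{eq:iso} holds with $K=8K_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:amenable}]
Suppose first that $V(r)/r^2\to\infty$, and that $f:\La(X)\to L^1$ is $1$-Lipschitz with compression $\omega(s)=\varepsilon s$. Given $n$, take $F$ from Lemma~\ref{lem:folner} and restrict $f$ to $\La(F)$. For $j\le n$ we may use \eqref{eq:test} with $Y=F$, $t=1/v_j$ and $r=r_j$. Proposition~\ref{prop:high} then gives
\[
\frac{\varepsilon\,n\,|F|}{1024}\le\sum_{j=1}^n\frac{v_j}{r_j}\,\cB_{1/v_j}(f;F)\le(8K+4)(\kappa+1)\,|F| .
\]
Since $n$ is arbitrary, $\varepsilon=0$. So there is no bi-Lipschitz embedding in this case.

Suppose now that $\liminf V(r)/r^2<\infty$. A finitely generated group whose growth is bounded by a polynomial along a sequence of radii tending to infinity has a nilpotent subgroup of finite index. This is Gromov's theorem \cite{Gromov}, in the form due to van den Dries and Wilkie \cite{DW}. By Bass's formula \cite{Bass}, a nilpotent group of growth degree at most $2$ contains $\Z^k$ with finite index, for some $k\le2$. The same is then true of $G$.

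If $k=2$, the inclusion of $\Z^2$ in $G$ is bi-Lipschitz. So $\La(\Z^2)$ embeds bi-Lipschitzly into $\La(X)$, and Theorem~\ref{thm:distortion} excludes an embedding into $L^1$. If $k=0$, then $\La(X)$ is finite and embeds. If $k=1$, let $z$ generate the cyclic subgroup and let $\gamma_1,\dots,\gamma_l$ represent its right cosets. The map $z^a\gamma_i\mapsto la+i$ is a bi-Lipschitz bijection from $G$ to $\Z$. Hence $\La(X)$ is bi-Lipschitz equivalent to $\Z_2\wr\Z$, which embeds bi-Lipschitzly into $L^1$ by \cite{NP08,CSV}.
\end{proof}

\begin{remark}
Let $H$ be a non-trivial finitely generated group and let $a\ne e$ be one of its generators. The elements of $H\wr G$ whose lamps all lie in $\{e,a\}$ form an isometric copy of $\La(X)$. The obstructions in Theorems~\ref{thm:distortion}, \ref{thm:compression} and~\ref{thm:amenable} therefore hold with $H$ in place of $\Z_2$. In particular $\Z\wr\Z^2$ does not embed bi-Lipschitzly into $L^1$, although $\Z$ and $\Z^2$ embed isometrically.
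\end{remark}

\begin{thebibliography}{99}

\bibitem{ABCRST} P. Alonso-Ruiz, F. Baudoin, L. Chen, L. Rogers, N. Shanmugalingam, and A. Teplyaev. Besov class via heat semigroup on Dirichlet spaces II: BV functions and Gaussian heat kernel estimates. \emph{Calc. Var. Partial Differential Equations}, 59, 2020.

\bibitem{Bass} H. Bass. The degree of polynomial growth of finitely generated nilpotent groups. \emph{Proc. London Math. Soc. (3)}, 25, 1972.

\bibitem{BGS} F. Baudier, C. Gartland, and Th. Schlumprecht. $L_1$-distortion of Wasserstein metrics: a tale of two distortions. \emph{Trans. Amer. Math. Soc. Ser. B}, 10, 2023.

\bibitem{BMSZ21} F. Baudier, P. Motakis, Th. Schlumprecht, and A. Zs\'ak. On the bi-Lipschitz geometry of lamplighter graphs. \emph{Discrete Comput. Geom.}, 66, 2021.

\bibitem{BMSZ22} F. Baudier, P. Motakis, Th. Schlumprecht, and A. Zs\'ak. Stochastic approximation of lamplighter metrics. \emph{Bull. Lond. Math. Soc.}, 54, 2022.

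\bibitem{CK} J. Cheeger and B. Kleiner. Differentiating maps into $L^1$, and the geometry of BV functions. \emph{Ann. of Math. (2)}, 171, 2010.

\bibitem{CSV} Y. Cornulier, Y. Stalder, and A. Valette. Proper actions of wreath products and generalizations. \emph{Trans. Amer. Math. Soc.}, 364, 2012.

\bibitem{CSC} T. Coulhon and L. Saloff-Coste. Isop\'erim\'etrie pour les groupes et les vari\'et\'es. \emph{Rev. Mat. Iberoamericana}, 9, 1993.

\bibitem{Diestel} R. Diestel. \emph{Graph Theory}. Fifth edition, Springer, 2017.

\bibitem{DW} L. van den Dries and A. J. Wilkie. Gromov's theorem on groups of polynomial growth and elementary logic. \emph{J. Algebra}, 89, 1984.

\bibitem{GLC} A. Gournay and C. Le Coz. Separation profile, isoperimetry, growth and compression. \emph{Ann. Inst. Fourier}, 73, 2023.

\bibitem{Gromov} M. Gromov. Groups of polynomial growth and expanding maps. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.}, 53, 1981.

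\bibitem{IVV} P. Ivanisvili, R. van Handel, and A. Volberg. Rademacher type and Enflo type coincide. \emph{Ann. of Math. (2)}, 192, 2020.

\bibitem{Kolyada} V. I. Kolyada. On relations between moduli of continuity in different metrics. \emph{Trudy Mat. Inst. Steklov.}, 181, 1988.

\bibitem{Ledoux} M. Ledoux. A simple analytic proof of an inequality by P. Buser. \emph{Proc. Amer. Math. Soc.}, 121, 1994.

\bibitem{NP08} A. Naor and Y. Peres. Embeddings of discrete groups and the speed of random walks. \emph{Int. Math. Res. Not. IMRN}, 2008.

\bibitem{NP11} A. Naor and Y. Peres. $L_p$ compression, traveling salesmen, and stable walks. \emph{Duke Math. J.}, 157, 2011.

\bibitem{NS} A. Naor and G. Schechtman. Planar earthmover is not in $L_1$. \emph{SIAM J. Comput.}, 37, 2007.

\bibitem{NY} A. Naor and R. Young. Vertical perimeter versus horizontal perimeter. \emph{Ann. of Math. (2)}, 188, 2018.

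\bibitem{Ryoo} S.-Y. Ryoo. Quantitative nonembeddability of groups of polynomial growth into uniformly convex spaces. arXiv:2207.11305.

\end{thebibliography}

\end{document}
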